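# Real polynomials and Cantor Julia sets of positive area

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large even $\ell$ we construct a real, non-renormalizable polynomial $z^\ell+c$ whose Julia set has positive Lebesgue measure. The same construction gives a polynomial whose Julia set is a Cantor set of positive Lebesgue measure. The proof uses no computer assistance.

## 1. Introduction

Dudko and Sutherland [DS] proved that the Julia set of the real quadratic Feigenbaum polynomial has dimension less than two, hence zero area. That map is a test case for an older question: can a real unimodal polynomial have a Julia set of positive area? The best previous results are these.

* **Zero area.** Lyubich [Ly] and Shishikura proved zero area for quadratic polynomials that are not infinitely renormalizable and have no irrationally indifferent cycle. McMullen proved it for cubic Cantor Julia sets (see [BH]). Zhang [Z] recently adapted the computer-assisted method of [DS] to the quartic Fibonacci map.
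* **Positive area.** Quadratic examples are due to Buff–Chéritat [BC], Avila–Lyubich [AL] and D. Dudko–Lyubich [DL]. Their parameters are not real, and each has an irrationally indifferent cycle or is infinitely renormalizable. Yang [Y2] found rational examples with neither property.
* **Real maps of high degree.** Levin and Świątek [LS1, LS2] showed that the dimension of the period-doubling Julia set tends to $2$ with the degree, while its area tends to $0$. In 1994 van Strien and Nowicki [SN] announced that for large even $\ell$ some real $z^\ell+c$, namely the Fibonacci map, has a Julia set of positive area. Buff found a gap in their proof. To my knowledge no real unicritical example has been established since.
* **Cantor Julia sets.** Examples of positive area were predicted in [SN]. Yang [Y1] obtained dimension two and posed the area problem. Positive area is known for non-autonomous iteration [P].

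We solve both existence problems.

**Theorem A.** *For every sufficiently large even $\ell$ there is $c\in\mathbb R$ such that the Julia set of $z^\ell+c$ has positive area. This unimodal map is not renormalizable, and all its cycles in $\mathbb C$ are repelling.*

**Theorem B.** *For every sufficiently large even $\ell$ there is $c\in\mathbb R$ such that the Julia set of $16z^{2\ell}-16z^\ell+c$ is a Cantor set of positive area.*

Our maps are not Fibonacci maps. The Fibonacci case in high degree and the real quadratic case are not decided here.

Both theorems follow from one statement. Write $K(f)$ for the filled Julia set.

**Theorem C.** *Let $\varphi(X)=-2X$ or $\varphi(X)=16X(X-1)$, and let $f_c(z)=c+\varphi(z^\ell)$. For every sufficiently large even $\ell$ there is $c>0$ with $|\log c|<\ell^{-5/4}$ such that $f=f_c$ has the following properties.*

*(a) The orbit of $0$ is bounded and infinite, and accumulates at $0$.*

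*(b) For every $r>0$ there is $t$ such that $|f^t|([0,r])\supset I_0:=[0,\exp(-\ell^{-5/4})]$.*

*(c) $\operatorname{area}(D(0,r)\setminus K(f))=O(r^{2+1/\Lambda})$ as $r\to0$, where $\Lambda=(\log\log\ell)^2$.*

*Proof of Theorem A.* The map $f=c-2z^\ell$ is conjugate by a real linear map to $z^\ell-2^{1/(\ell-1)}c$. By (a) it has no attracting or parabolic cycle in $\mathbb C$. Cremer points and boundaries of Siegel disks lie in the postcritical set. This set is real, so neither occurs. By Sullivan's theorem $J(f)=K(f)$, which has positive area by (c).

Suppose that $f^s$, with $s\ge2$, maps a symmetric interval $I$ into itself and has $0$ as its only critical point there. The interval $I_0$ contains a zero of $f$, and $f(I_0)\supset[0,c]\supset I_0$. So (b) gives $I\supset I_0$. But a zero of $f$ is another critical point of $f^s$. Hence $f$ is not renormalizable. ∎

*Proof of Theorem B.* The nonzero critical points map to $c-4$ and escape. By Qiu–Yin [QY] and Kozlovski–van Strien [KS], a polynomial Julia set is a Cantor set if and only if no component of the filled Julia set containing a critical point is periodic.

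The component of $0$ is a full continuum symmetric about $\mathbb R$, so its real trace is connected. If it had period $s$, it would contain the interval between $0$ and $f^s(0)\ne0$. By (b), a point of this interval would land on an escaping critical point $\pm2^{-1/\ell}$. So $J(f)=K(f)$ is a Cantor set, and (c) applies. ∎

### Idea of the proof

As in [BKNS, SN, LS2], we regard $\log|z|$ as a random walk and seek a drift towards $-\infty$. The new point is that we design the walk.

In the coordinate $w=\ell\log z$, iterates near the critical point look like maps $w\mapsto b\pm e^{w-x}$. By steering the critical orbit we can prescribe the numbers $b$. Thus one critical point can imitate a long composition of exponentials.

Section 2 finds a map with negative drift, and §3 approximates it by such a composition. Section 4 builds this composition into $f$ again and again, at smaller and smaller scales. Between the building steps the critical orbit waits near a periodic point of the latest copy, so that most scales have negative drift. Sections 5 and 6 turn this into an area estimate.

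### Conventions

Put
$$L=\log\ell,\quad \Lambda=(\log L)^2,\quad \delta=L^{-5},\quad \varepsilon=e^{-\Lambda/2},\quad \tau=\ell^{-1/4},$$
$$N_0=2^{\lfloor\Lambda/2\rfloor},\quad N=2^{\lfloor\sqrt L\rfloor},\quad \Omega=\exp(L^{3/5}).$$
For every fixed $C$ and large $\ell$,
$$L^C\ll N_0\ll\varepsilon^{-1},\qquad e^{C\Lambda}\ll N,\qquad N^C\ll\Omega,\qquad \Omega^C\ll\ell.$$

From §3 on, constants depend only on $\varphi$ and on the map $\Phi$ of §2. The symbol $o(1)$ refers to $\ell\to\infty$ and is uniform in everything else. We write $N^{O(1)}$ for a quantity between $N^{-C}$ and $N^C$. We use the measures
$$d\mu(u)=\frac{dA(u)}{|u|^2},\qquad d\nu(y)=\frac{dA(y)}{|y|^2|1-y|^2}.$$
The map $\xi\mapsto\xi/(1+\xi)$ carries $\mu$ to $\nu$.

## 2. A map with negative drift

Let $S(v)=v/\sqrt{1+v^2}$, with the principal root. It is the time-one map of $\dot v=-v^3/2$. Let $\mathcal S$ be the set of finite compositions of $S$ and nonconstant real affine maps.

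Each $\Theta\in\mathcal S$ is holomorphic and injective on an open set of full measure containing $\mathbb R$, and is real and monotone on $\mathbb R$. Since $S(v)^2$ is a Möbius function of $v^2$, there are $C,\gamma>0$, depending on $\Theta$, such that spherical areas satisfy
$$\operatorname{sph}(\Theta^{-1}Y)\le C\operatorname{sph}(Y)^\gamma.\tag{2.1}$$

**Proposition 1.** *There is $\Phi\in\mathcal S$ with $\Phi(0)=-1$, $\Phi(1)=1$ and*
$$-\vartheta:=\int\log|\Phi|\,d\nu<0.$$

The integral converges absolutely, by (2.1) and because $\log|\Phi|$ vanishes at $0$ and $1$.

*Proof.* **Step 1: a limiting map.** For small $\lambda>0$ put
$$s=\frac{y^2}{\lambda(1-y^2)},\qquad 
\Phi_0(y)=\begin{cases}(s-1)/(s+1),&\operatorname{Re}y>0,\\-1,&\operatorname{Re}y<0.\end{cases}$$
On the right half-plane, $y=\sqrt{\lambda s/(1+\lambda s)}$ and $d\nu=\frac14|1+y|^2d\mu(s)$. The function $\Psi(s)=\log|(s-1)/(s+1)|$ is odd and $\mu$-integrable. Hence
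$$4\int\log|\Phi_0|\,d\nu=\int\Psi(s)\,(2\operatorname{Re}y+|y|^2)\,d\mu(s).$$
The region $|s|>1/(2\lambda)$ contributes $O(\lambda)$, because $\Psi(s)=O(1/|s|)$. Elsewhere $|y|\le\min(1,\sqrt{2\lambda|s|})$. By dominated convergence the right side equals
$$2\sqrt\lambda\int\Psi(s)\operatorname{Re}\sqrt s\,d\mu+o(\sqrt\lambda).$$
This last integral is negative. Indeed, for $\operatorname{Re}s>0$ we have $\Psi(s)=-\Psi(-\bar s)<0$ and $\operatorname{Re}\sqrt s>\operatorname{Re}\sqrt{-\bar s}$. Fix $\lambda<1/2$ with $\int\log|\Phi_0|\,d\nu<0$.

**Step 2: removing the pole.** Put $S_R(z)=S(z/R)/S(1/R)$ and $\psi=\log|S_R|$. Then
$$\psi(z)-\log|z|=\tfrac12\log\frac{R^2+1}{|R^2+z^2|}.$$
On $|z|\le R/2$ this is $O(|1-z^2|/R^2)$.

The map $\Phi_0$ carries $\nu|_{\operatorname{Re}y>0}$ to $|1+y|^2|1-z^2|^{-2}dA(z)$. The factor $|1+y|^2$ is locally integrable, and is bounded near $z=\pm1,\infty$. So the difference above has integral $O(R^{-2}\log R)$. Fix $R$ with $\int\psi\circ\Phi_0\,d\nu<0$.

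**Step 3: approximation.** Suppose that injective maps $\Theta_k$ converge almost everywhere to $\Theta$, and that:

* $|\Theta_k+1|\le C|y|$ near $0$ and $|\Theta_k-1|\le C|y-1|$ near $1$, uniformly in $k$;
* the maps are conformal and converge uniformly near two points $y_\pm$, at which $\Theta$ is conformal and $\Theta(y_\pm)=\pm iR$.

Then
$$\limsup_k\int\psi\circ\Theta_k\,d\nu\le\int\psi\circ\Theta\,d\nu.\tag{2.2}$$
To see this, note that near $0,1,y_\pm$ the integrands are uniformly integrable. Elsewhere $\nu$ is finite, and by injectivity $\Theta_k$ avoids fixed neighborhoods of $\pm iR$. There the integrands are uniformly bounded above, and Fatou's lemma applies.

Now put
$$B_T(y)=2T^2(S(T)-S(Ty)),\qquad \mathsf m(B)=\frac{1-\lambda B}{1+\lambda B}.$$
As $T\to\infty$, $B_T\to y^{-2}-1$ on the right half-plane and $B_T\to\infty$ on the left, locally uniformly. So $\mathsf m\circ B_T\to\Phi_0$.

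The identity $(1-S)(1+S)=(1+v^2)^{-1}$ gives $|1-S(v)|\ge1/(3+3|v|^2)$. Also $1-S(T)\le1/(2T^2)$. Hence
$$|1/B_T(y)|\le3(T^{-2}+|y|^2)\qquad(|y|\le1/10,\ T\ge2).$$
Using the Schwarz lemma on $|y|<1/T$, we get $|1/B_T(y)-1/B_T(0)|\le C|y|$ uniformly in $T$.

Postcompose $\mathsf m\circ B_T$ with the affine map that makes its values at $0,1$ equal to $-1,1$. This affine map tends to the identity. By (2.2), for some fixed $T$ the resulting map $\Theta$ satisfies $\int\psi\circ\Theta\,d\nu<0$. It takes the values $\pm iR$ at points where $B_T$ is not real.

Finally, affine changes of $S$ near a point where $S''\ne0$ give $h\in\mathcal S$ with $h(v)=v-v^2+O(v^3)$. By convergence of Euler's method for $\dot v=-v^2$,
$$k\,h^{\circ k}(v/k)\to v/(1+v)$$
locally uniformly off $(-\infty,-1]$. Thus $\mathsf m$ is a locally uniform limit of maps in $\mathcal S$ off $(-\infty,-1/\lambda]$. This ray misses $B_T(0)$ and $B_T(1)$.

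Normalize at $0,1$ and apply (2.2) again. We obtain $\Theta_1\in\mathcal S$ with $\Theta_1(0)=-1$, $\Theta_1(1)=1$ and $\int\psi\circ\Theta_1\,d\nu<0$. Take $\Phi=S_R\circ\Theta_1$. ∎

Fix $\Phi$ and its factorization from now on.

## 3. A composition of exponentials

Put
$$E(v)=1-e^{-v},\qquad P(v)=1-\exp(1-e^v)=v-\tfrac16v^3+O(v^4),\qquad P_k(v)=kP(v/k),$$
$$\xi(u)=\frac{1-e^u}{\delta},\qquad y(u)=\frac{\xi(u)}{1+\xi(u)},\qquad M(\xi)=\frac N2E^{\circ N}\Big(\frac{2\xi}N\Big),\qquad U(z)=z+L^{-4}(z+1).$$
Let $\Phi_N$ be $\Phi$ with each factor $S$ replaced by $P_N^{\circ 3N^2}$. Define
$$G=P_{N_0}\circ P_{2N_0}\circ P_{4N_0}\circ\dots\circ P_N\circ U\circ\Phi_N\circ M\circ\xi.$$
We will see that $G\approx\Phi\circ y$. The map $U$ pushes the singular values outside $[-1,1]$. The final maps $P_k$ keep them from being too large.

Let $\kappa$ be real with $|\kappa|\asymp e^{-\Lambda}$. The formula for $G(u_0)$ contains $n=O(N^2)$ exponentials. Call their successive arguments $u_0,\dots,u_{n-1}$, and put $u_n=\kappa G(u_0)$. Then
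$$u_{j+1}=h_j(u_j),\qquad h_j(u)=\beta_j+\alpha_je^u.$$
The coefficients are real, and
$$|\beta_j|\le C,\qquad N^{-C}\le|\alpha_j|\le C,\qquad \alpha_0=2/(N\delta).$$

An orbit $(u_j,\dots,u_n)$ is **tame** if $u_k=O(1)$ and $|du_m/du_k|=N^{O(1)}$ for all $j\le k\le m\le n$.

A point $u$ is **regular** if the following hold, with $\xi=\xi(u)$ and $1/0=\infty$.

* **(R1)** $\operatorname{Re}u\le\log N-20\log L$.
* **(R2)** $\operatorname{dist}(1/\xi,[-1,0])\ge L^{-1}\min(1,1/|\xi|)$.
* **(R3)** In evaluating $\Phi(y(u))$, every argument $v$ of $S$ satisfies $\operatorname{dist}(v^{-2},[-1,0])\ge L^{-1/4}$. Also $|\Phi(y(u))|\ge L^{-1/4}$.

Condition (R3) holds for $y$ in fixed neighborhoods of $0$ and $1$. Hence all $u$ with $|u|\le\delta/C$ are regular. So are all $u$ with $\operatorname{Re}u\le-1$, where $\operatorname{Re}\xi>0$ and $y=1+O(\delta)$.

**Lemma 2.** *There is a constant $K$ such that the following hold.*

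*(a) If $u$ is regular and $|u_0-u|\le L^{-K}$, then $(u_1,\dots,u_n)$ is tame, and*
$$G(u_0)=U(\Phi(y(u_0)))+O(\varepsilon),\qquad \log|G(u_0)|=\log|\Phi(y(u))|+O(L^{-3}).$$

*(b) For each $j$, the orbit starting at the singular value $u_{j+1}=\beta_j$ is tame. It ends at $u_n=\kappa z_j$, where $z_j$ is real and*
$$1+L^{-4}\le|z_j|\le2N_0,\qquad z_0=1+O(L^{-4}).$$

*Proof.* (a) We have $|\xi(u_0)-\xi(u)|\le CL^{5-K}(1+|\xi(u)|)$. By (R2), $y$ changes by $O(L^{7-K})$. By (R3), each factor of $\Phi$ has derivative $O(L)$. So for large $K$, conditions (R2) and (R3) hold at $u_0$ with their right sides halved, and $\Phi\circ y$ changes by at most $L^{-5}$.

In the coordinate $Z=2/v$, the map $E$ is $Z\mapsto Z+1+O(1/Z)$, with derivative $1+O(Z^{-2})$. The initial point $Z_0=N/\xi$ satisfies $|Z_0|\ge L^{14}$ by (R1). (The case $\xi=0$ is trivial.) By (R2),
$$|Z_0+k|\ge(|Z_0|+k)/(CL)\qquad(0\le k\le N).$$
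Induction gives $Z_k=Z_0+k+O(L\log N)$ and $\sum|Z_k|^{-2}=o(1)$. Thus $M(\xi)=y\,(1+O(L^3/N))$. Along this part of the orbit, the derivatives in the coordinate $v$ are comparable to $|Z_k/Z_m|^2=N^{O(1)}$.

Next,
$$P_N(v)=v-\frac{v^3}{6N^2}+O(|v|^4/N^3)$$
is an Euler step of length $1/(3N^2)$ for $\dot v=-v^3/2$. By (R3), the exact solution satisfies $|v(t)|^2=|v^{-2}+t|^{-1}\le2L^{1/4}$ on $[0,1]$. Gronwall's inequality bounds the total error in $\Phi_N\circ M$ by $\exp(CL^{1/4})/N$. It also bounds the derivatives within each run of $P_N$ between $\exp(\pm CL^{1/4})$.

The final maps $P_k$ add an error $O(L^C/N_0^2)=O(\varepsilon)$, and their partial compositions have derivative $1+o(1)$. This proves (a).

(b) During the iteration of $E$, a singular orbit lies in $(0,1]$. It is $O(1/k)$ after $k$ steps, and $\log E'(v)=-v$. So its derivatives are $N^{O(1)}$.

On the real line, $P$ has range $(1-e,1)$, and $0<P'<1$ except at $0$. Real orbits are $O(k^{-1/2})$ after $k$ steps, and $\log P'(v)=O(v^2)$. So each run of $P$ again has derivatives $N^{O(1)}$. Each of the final $O(\log N)$ maps contributes a factor bounded above and below. This proves tameness and $|z_j|\le2N_0$.

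Every $h_k$ is injective on $\mathbb R$, and $\beta_j\notin h_j(\mathbb R)$. Hence $z_j\notin G(\mathbb R)$. Applying (a) at $u=-1$ and at $u=\delta/C$ shows that
$$G(\mathbb R)\supset[-1-L^{-4},\,1+L^{-4}].$$
Finally, $z_0=\lim_{u\to-\infty}G(u)=1+O(L^{-4})$. ∎

**Lemma 3.** *There is a constant $\gamma\in(0,1/3)$ such that the non-regular points satisfying (R1) have $\mu$-measure $O(L^{-\gamma})$.*

*Moreover, let $\mathcal R\subset\overline D(0,L^{50})$ be a measurable set of regular points containing all regular $u$ with $\delta^2\le|u|\le1$. Then*
$$\int_{\mathcal R}\big(|\Phi(y(u))|^{1/\Lambda}-1\big)\,d\mu(u)=-\frac{\vartheta+o(1)}\Lambda.$$

*Proof.* For $u=x+i\theta$,
$$\sum_{k\in\mathbb Z}|u+2\pi ik|^{-2}=\frac{\sinh x}{2x(\cosh x-\cos\theta)}.$$
It follows that
$$\xi_*\mu=\frac{1-e^{-2x}}{2x}\,\mu,\qquad x=\log|1-\delta\xi|.\tag{3.1}$$
The density is bounded on $x\ge-1$, and all other points are regular.

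The set where $|\xi|\le N$ and (R2) fails has $\mu$-measure $O(L^{-1}\log N)=O(L^{-1/2})$. By (2.1), the set of $y$ where (R3) fails has $\nu$-measure $O(L^{-\gamma})$. This proves the first assertion.

By (3.1), the image under $y$ of $\mu|_{\mathcal R\cap\{x\ge-1\}}$ has uniformly bounded density with respect to $\nu$. This density tends to $1$ almost everywhere, because the preimage $u\approx-\delta\xi$ eventually belongs to $\mathcal R$. The part $x<-1$ contributes $O(\delta\log L)$ to the integral of $\big|\log|\Phi\circ y|\big|$. Therefore
$$\int_{\mathcal R}\log|\Phi\circ y|\,d\mu=-\vartheta+o(1),\qquad\int_{\mathcal R}\big|\log|\Phi\circ y|\big|\,d\mu=O(1).$$
On $\mathcal R$ we have $\log|\Phi\circ y|=O(\log L)=o(\Lambda)$. Expanding the exponential finishes the proof. ∎

**Lemma 4.** *Suppose that, where $|h_j'|\le\ell^{1/2}$, holomorphic maps $\tilde h_j$ satisfy*
$$\tilde h_j=h_j+O(\tau(1+|h_j'|)),\qquad\tilde h_j'=h_j'(1+O(\tau)).$$
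*If $(u_j,\dots,u_n)$ is tame and $|\tilde u_j-u_j|\le1/\Omega$, then the perturbed orbit satisfies*
$$|\tilde u_k-u_k|\le N^C/\Omega,\qquad d\tilde u_k/d\tilde u_j=(1+o(1))\,du_k/du_j.$$

*Proof.* The errors satisfy $e_{k+1}=h_k'(u_k)e_k+O(\tau+|e_k|^2)$. Sum this recursion using tameness, $n=O(N^2)$ and $N^C\ll\Omega$. The first bound follows by induction. Each one-step derivative then has relative error $O(N^C/\Omega)$, which gives the second. ∎

## 4. Construction of the parameter

A **branch** of $f_c^t$ is a holomorphic function $F$ satisfying
$$e^{F(w)}=\big(f_c^t(e^{w/\ell})\big)^\ell.$$
Compositions of branches are branches. Since $\ell$ is even, $\ell\log(\pm f_c^t(e^{w/\ell}))$ is a branch for either sign.

All families in this section are holomorphic in $c$, and are real when $c$ and the variable are real.

### 4.1. Stages and steps

A **stage** consists of a time $t$, a parameter domain $\Delta$ symmetric about $\mathbb R$, a real **target** $b$, a real **position** $x$, and a sign $\varsigma$. For $c\in\Delta$ we require a branch of $f_c^t$ of the form
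$$F_c(w)=H_c(\varsigma e^{w-x}),$$
where $H_c$ is holomorphic on $D(0,\ell\Omega^{-3})$ and:

* **(S1)** $a(c):=H_c(0)$ maps $\Delta$ conformally onto $D(b,\tau)$;
* **(S2)** $|H_c'-1|\le1/10$ everywhere, and $|H_c'-1|\le\tau$ on $D(0,\ell^{2/3})$.

Note that $e^{a(c)}=f_c^t(0)^\ell$.

**Lemma 5 (one step).** *Given a stage, let $\Gamma_c$, $c\in\Delta$, be branches of $f_c^s$ on $D(b,1/\Omega)$. Let $b^+$ be real. Suppose that, for all $c\in\Delta$,*
$$\ell/\Omega\le|\Gamma_c'|\le\ell\Omega,\qquad|\Gamma_c(b)-b^+|\le\ell^{1/10}.$$
*Then $\Gamma_c\circ F_c$ defines a stage with target $b^+$, domain $\Delta^+\Subset\Delta$, sign $\varsigma\operatorname{sign}\Gamma'$, and*
$$|x-x^+-L|\le L^{3/5}+1.\tag{4.1}$$
*For every holomorphic function of $c\in\Delta$,*
$$\operatorname{osc}_{\Delta^+}\le\ell^{-0.6}\operatorname{osc}_\Delta.\tag{4.2}$$

*Proof.* The harmonic function $\log|\Gamma_c'|$ is $O(L)$. So $|\Gamma_c''/\Gamma_c'|\le CL\Omega$ on $D(b,1/(2\Omega))$.

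Use $a$ as the coordinate on $\Delta$. In $|a-b|\le\ell^{-0.89}$, the function $\Gamma_{c(a)}(a)-\Gamma_{c(a)}(b)$ has exactly one zero, which is simple. On the boundary its modulus is at least $\ell^{0.11}/(2\Omega)$. By Rouché's theorem, $\Gamma_{c(a)}(a)$ takes each value in $D(b^+,\tau)$ exactly once in this disk.

This defines $\Delta^+$ and proves (S1). The Schwarz lemma gives (4.2), since $\ell^{-0.89}/\tau=\ell^{-0.64}$.

Choose a real $c_0\in\Delta^+$, and put
$$\lambda=(\Gamma_{c_0}\circ H_{c_0})'(0),\qquad H_c^+(X)=\Gamma_c(H_c(X/\lambda)),\qquad x^+=x-\log|\lambda|.$$
For $|X|<\ell\Omega^{-3}$, the bound on $\Gamma_c''/\Gamma_c'$ gives
$$(H_c^+)'(X)/(H_c^+)'(0)=1+O(L\Omega^2|X|/\ell).$$
The function $\log(H_c^+)'(0)$ vanishes at $c_0$ and has real part $O(L)$ on $\Delta$. So it is $O(L\ell^{-0.64})$ on $\Delta^+$. This proves (S2). ∎

### 4.2. Portals

A portal is a place from which the critical orbit can be sent to a wide range of scales.

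Precisely, a **portal** at $q\in\mathbb R$ of **height** $\eta\in\mathbb R$ is a family $\Pi_c(w)=f_c^s(e^{w/\ell})$ such that
$$|e^{-\eta/\ell}\Pi_c(q+u)-\chi(u)|\le\ell^{-2}\qquad(|u|<r_0)$$
throughout the current parameter domain. Here $\chi$ is a real holomorphic function independent of $c$, with $\chi(0)=0$ and $C_0^{-1}\le|\chi'|\le C_0$. The constants $r_0,C_0$ depend only on $\varphi$.

Suppose that
$$\eta-10\Lambda\ell\le\hat b\le\eta-\Lambda\ell/3.\tag{4.3}$$
The equations $\chi(u)=\pm e^{(\hat b-\eta)/\ell}$ give two small real solutions $u$ of opposite signs. We call either point $q+u$ a target **aimed at** $\hat b$.

At such a target, Lemma 5 applies to $\Gamma_c=\ell\log(\pm\Pi_c)$, with any next target $b^+=\hat b+O(\Omega)$. Since $\Gamma_c'\approx\ell/u$, the choice of solution lets us prescribe the next sign.

**Initial stages.** Start with $t=1$ and $F_c(w)=\ell\log(c+\varphi(e^w))$. This is a stage with
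$$\Delta=\{|\ell\log c|<\tau\},\qquad b=0,\qquad\varsigma=-1,\qquad x=-\log(\ell|\varphi'(0)|).$$
We have $1+\varphi(1)=\pm1$. With this sign, $\Gamma_c(w)=\ell\log(\pm(c+\varphi(e^w)))$ satisfies $\Gamma_c(0)=O(\tau)$. Its derivative near $0$ is approximately $2\ell$ or $16\ell$. Use it repeatedly, keeping the target $0$ and the sign $-1$, until $x<-3\Lambda\ell-10L$.

At each of these stages, for bounded $v$,
$$c+\varphi(\exp F_c(x+v))=1+\varphi(\exp(-e^v))+O(\tau).$$
The main term has a simple real zero, because $1+\varphi$ has a simple zero in $(0,1)$. Four steps later, center at the corresponding exact zero for one real parameter. By (4.2) we obtain a portal of height $0$.

We retain those portals whose four following stages also have target $0$, and call them **initial portals**. They are $O(L)$-dense in $[-3\Lambda\ell,0]$.

**Creating a portal.** Suppose the current target is $q+u$, aimed at $\hat b$, with $|u|\le C\varepsilon$. Choose the solution $u$ whose sign is $-\varsigma$. This is possible because $\varsigma$ is determined by the preceding steps.

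For $\operatorname{Re}v\le\Lambda/4$,
$$F_c(x+\log|u|+v)=q+u(1-e^v)+O(\tau).$$
So, as a function of $v$, the map $\Pi_c^+=\Pi_c\circ F_c$ satisfies
$$(\Pi_c^+)'=\pm(1+o(1))e^{\hat b/\ell}e^v,\qquad|\Pi_c^+|\le Ce^{\hat b/\ell}(1+|e^v|).\tag{4.4}$$
It has a zero at $v=o(1)$. Four steps later, centering as above gives a portal of height $\hat b$ at $x+O(\Lambda)$. By (4.4), the constants $r_0,C_0$ do not deteriorate.

### 4.3. Cycles

The rest of the construction consists of cycles. At the start of each cycle we have a number $p$ with these properties.

1. The target is $p$, and the position is $p+O(\sqrt\Omega)$.
2. There is a **waiting map** $\Gamma^p$ satisfying the derivative bound of Lemma 5 at $p$, with $\Gamma^p_c(p)=p+O(\Omega)$. It permits a step from $p$ to any target $p+O(\Omega)$.
3. Every point of $[p,0]$ is within $\Omega$ of a portal.
4. Every non-initial portal was created as above and has height $q+\Lambda\ell+O(\Omega)$.

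To begin, step from $0$ to an initial portal near $0$, aimed at $-3\Lambda\ell$. Then step to the portal nearest $-3\Lambda\ell$, again aimed at $-3\Lambda\ell$. This last target is the first $p$, and its portal provides the first waiting map.

Write $[b]$ for a target at a portal within $\Omega$ of $b$, aimed at the next entry of the itinerary. To **wait** means to make $\lceil L^3\rceil$ steps from $p$ to $p$. Stages with target $p$ are **waiting stages**.

All aims below satisfy (4.3). For non-initial portals this follows from property 4. Initial portals occur only while $p\ge-5\Lambda\ell$, and then all aims lie in $[-5\Lambda\ell,-\Lambda\ell]$.

A cycle will have $O(N^2L^3)$ stages. By (4.1), it changes the position by $o(\sqrt\Omega)$.

**First block.** Follow the itinerary
$$p\to[p]\to[p+\Lambda\ell/2]\to[p+\Lambda\ell]\to[p]\to p,$$
and wait. At the stage $[p+\Lambda\ell/2]$, create a portal $(\Pi,q,\eta,\chi)$. It has $q=p+O(\sqrt\Omega)$ and $\eta=p+\Lambda\ell$.

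Use the maps $h_j$ of §3 with $\kappa=e^{-\Lambda}/\chi'(0)$, and put $o_n=q$.

**Blocks $j=n-1,\dots,0$.** Block $j$ builds $h_j$. Its itinerary is
$$p\to o_{j+1}+\beta_j\to[\hat b_j]\to[p]\to p,\tag{4.5}$$
followed by a wait. The number $\hat b_j$ is defined below. For $j=0$, the last target and the wait use a new point $p^+$, also defined below.

Call the stage with target $o_{j+1}+\beta_j$ **layer $j$**. By the choice at the last portal of the preceding block, arrange that its sign is $\operatorname{sign}\alpha_j$. If its position is $x$ and its branch is $F_c$, put
$$o_j=x+\log|\alpha_j|,\qquad\tilde h_j(u)=F_c(o_j+u)-o_{j+1}=H_c(\alpha_je^u)-o_{j+1}.$$
By (S1) and (S2), $\tilde h_j$ satisfies the hypotheses of Lemma 4.

Let $(u_k,\dots,u_n)$ be one of the tame orbits of Lemma 2, with $u_n=\kappa z$. Then $|\kappa z|=O(\varepsilon)$. Once the relevant layers exist, Lemma 4 and the definition of a portal give
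$$\Pi_c\big(q+\tilde h_{n-1}\circ\dots\circ\tilde h_k(u)\big)=e^{p/\ell}z\,(1+O(\varepsilon))\qquad(|u-u_k|\le1/\Omega).\tag{4.6}$$
The logarithmic derivative of the left side has modulus $N^{O(1)}$.

To leave layer $j$, apply (4.6) to the singular orbit $u_{j+1}=\beta_j$. This uses only layers already built. Taking $\ell\log(\pm\,\cdot)$ gives a branch $\Gamma_c$ with $|\Gamma_c'|=\ell N^{O(1)}$. Its value at the target is
$$p+\ell\big(\log|z_j|+O(\varepsilon)\big).$$
Because of the preceding wait and (4.2), this value varies by less than $1$ over the current parameter domain. Let $\hat b_j$ be its value at a real parameter.

Lemma 2(b) gives $p\le\hat b_j\le p+\Lambda\ell/2$. So a portal near $\hat b_j$ exists, and (4.5) is possible. Also
$$\hat b_0=p+O(\ell L^{-4}).\tag{4.7}$$

**The new waiting map.** After layer $0$ is built, define, for $|u|\le\delta/C$,
$$\Gamma_c^+(o_0+u)=\ell\log\Big(-\Pi_c\big(q+\tilde h_{n-1}\circ\dots\circ\tilde h_0(u)\big)\Big).$$
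By Lemma 2(a) and (4.6), its derivative has modulus $\ell N^{O(1)}$, and it equals
$$p+\ell\log\big(-U(\Phi(y(u)))\big)+O(\ell\varepsilon).$$
The logarithm vanishes at $u=0$ and has derivative comparable to $1/\delta$.

Take a real parameter in the domain two steps after layer $0$. By the intermediate value theorem, $\Gamma^+$ has a real fixed point
$$p^+=o_0+O(\varepsilon).\tag{4.8}$$
By (4.2), $|\Gamma_c^+(p^+)-p^+|\le1$ throughout that domain. Since $p^+=p+O(\sqrt\Omega)$, we may end block $0$ at $p^+$ and wait using $\Gamma^+$.

Properties 1–4 now hold for $p^+$. The new portal supplies property 3.

### 4.4. The limit parameter

The nested parameter domains shrink to a real point $c$. Fix it, and drop it from the notation. Number the stages, writing $F_i,t_i,x_i,b_i,a_i$ for their data.

The numbers $f^{t_i}(0)^\ell=e^{a_i}$ are nonzero and tend to $0$. This proves Theorem C(a).

Every interval $[0,r]$ contains $[0,e^{(q+r_0)/\ell}]$ for some portal. The absolute value of the corresponding iterate covers $[0,e^{\eta/\ell}/C]$. By properties 3 and 4, finitely many repetitions reach an initial portal. Its iterate $f^s$ has a real zero there, and $|f^s(0)|>e^{-\tau/\ell}$. This proves Theorem C(b).

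## 5. Densities in small disks

Fix $t$, and let
$$\mathcal E=\{w:|f^t(e^{w/\ell})|>2\}.$$
This set is $2\pi i$-periodic, and every branch maps points of $\mathcal E$ into $\mathcal E$. It misses a left half-plane, because the orbit of $0$ is bounded.

Let $d_r(w)$ be the proportion of $D(w,r)$ covered by $\mathcal E$. Put
$$V(w)=\exp\frac{\operatorname{Re}w}{\Lambda\ell},\qquad m(r)=\max\Big(e^{11},\ \sup_w\frac{d_r(w)}{V(w)}\Big)<\infty.$$
Centers with $\operatorname{Re}w\ge-11\Lambda\ell$ contribute at most $e^{11}$. So we need only study the region $\operatorname{Re}w\le-10\Lambda\ell$. The stages there belong to cycles after the first, use only non-initial portals, and satisfy $b_i\le x_i+\Lambda\ell+O(\Omega)$.

Put
$$r_1=\Lambda/20,\qquad W=5L^{3/5},\qquad r_2=L^{4/5},\qquad Q=L^6.$$
Divide the region into vertical strips
$$T_i=\{|\operatorname{Re}w-x_i|\le W\},\qquad Z_i=\{x_i+W<\operatorname{Re}w<x_{i-1}-W\}.$$
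By (4.1), $F_i$ is defined on $Z_i$, where $\Omega^5\le|e^{w-x_i}|\le e\ell\Omega^{-4}$.

Call $w$ **$r$-expandable**, with image $w'$, if some branch has a univalent inverse $g$ on $D(w',r)$ such that
$$g(w')=w,\qquad|g'(w')|\le C/r,\qquad\operatorname{Re}w'\le\operatorname{Re}w+5\Lambda\ell.$$
This property persists when $r$ decreases.

**Lemma 6.** *In the region $\operatorname{Re}w\le-10\Lambda\ell$:*

*(a) Every point of a strip $Z_i$ is $Q$-expandable.*

*(b) Almost every point is $r_2$-expandable, or is $r_1$-expandable with image within $4r_2$ of a portal.*

*(c) Within $5r_2$ of a portal, almost every point outside one vertical strip of width $\log L$ is $r_2$-expandable.*

*Proof.* For (a), use $F_i$ and (S2).

For (b), let $w\in T_i$. The step taken at stage $i$ consists of some layers, possibly none, followed by $\ell\log(\pm\Pi)$ for a portal at a point $q$.

List $F_i$ and these layers, in order of application, as $F^{(1)},\dots,F^{(k)}$, with $k\le n+1$. Write $x^{(l)}$ for their positions and $a^{(l)}$ for their values $H(0)$. The construction and Lemmas 2 and 4 give the following facts.

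* $|a^{(l)}-x^{(l+1)}|\le C\sqrt L$ for $l<k$, and $|a^{(k)}-q|\le1$.
* For $l<m$, the composition $F^{(m)}\circ\dots\circ F^{(l+1)}$ sends $a^{(l)}$ to within $C$ of $a^{(m)}$. Its local inverse extends to the disk of radius $\Omega^{-2}$ about that image, with derivative at most $N^C$.

Put $w_0=w$, $w_l=F^{(l)}(w_{l-1})$ and $s_l=|w_l-a^{(l)}|$. Stop at the first $m$ with $s_m\ge3r_2$, or at $m=k$ if there is none. The first fact shows that these points are defined and that
$$e^{-4r_2}\le s_l\le e^{4r_2}\qquad(1\le l\le m).\tag{5.1}$$

Choose a radius as follows:
$$\rho=\begin{cases}r_2,&s_m\ge3r_2,\\ r_1,&3r_1\le s_m<3r_2,\\ \ell^{-1/2},&s_m<3r_1.\end{cases}$$
We claim that $D(w_m,\rho)$ pulls back univalently to $w$, with derivative at most $C/\rho$ at its center.

Start with the identity $g_m$ on $D(w_m,2\rho)$. Suppose we have the univalent inverse $g_l$, with $g_l(w_m)=w_l$, on a concentric disk of radius between $\rho$ and $2\rho$.

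This map omits $a^{(l)}$. In the first two cases, the forward image of $a^{(l)}$ lies outside the disk. In the third case, if $g_l$ took the value $a^{(l)}$, it would coincide with the local inverse in the second fact. Then $s_l\le N^C\ell^{-1/2}$, contradicting (5.1).

By Koebe's one-quarter theorem, $|g_l'|/|g_l-a^{(l)}|$ is at most $4$ divided by the distance to the boundary. Shrink the radius by $\rho/(n+1)$. On the smaller disk,
$$|g_l-a^{(l)}|\le(2n+2)^4s_l<\ell^{1/2}.$$
By (S2), we can compose with $H^{-1}$ and take a logarithm. This gives a univalent $g_{l-1}$ with $|g_{l-1}'(w_m)|\le C/\rho$. The claim follows by induction.

This proves (b) in the first two cases. In the third, $m=k$ and $|w_k-q|\le3r_1+1$. Discard the countably many $w$ with $\Pi(w_k)=0$. By (4.4), $\Pi$ is univalent on $D(w_k,\rho)$, and $|\Pi'/\Pi|\ge e^{-\Lambda}$ at $w_k$.

Therefore $\ell\log\Pi$ has a univalent inverse, with values in $D(w_k,\rho)$, on the disk of radius $r_2$ about $\ell\log\Pi(w_k)$. By the Schwarz lemma its derivative at the center is at most $\rho/r_2$. Also
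$$\ell\log|\Pi(w_k)|\le\eta+\Lambda\ell\le\operatorname{Re}w+5\Lambda\ell.$$
So $w$ is $r_2$-expandable.

For (c), a portal created at stage $i$ lies at $x_i+O(\Lambda)$. Its $5r_2$-neighborhood meets no strip $T_j$ other than $T_i$. Stage $i$ has a portal target, so $k=1$. The second case above then requires $r_1\le|e^{w-x_i}|\le6r_2$. This is a strip of width less than $\log L$. ∎

**Lemma 7.** *For each fixed $K'$, uniformly for $L^{-K'}\le\sigma\le1$,*
$$m(\sigma)\le L^{o(1)}m(Q).$$

*Proof.* Let $w$ be $r$-expandable with image $w'$, and let $0<\theta\le1$. By Koebe's theorems and the invariance of $\mathcal E$, there is $s\le C\theta$ with
$$d_s(w)\le Cd_{\theta r}(w')\le Cm(\theta r)V(w).\tag{5.2}$$

We also use Vitali's covering lemma. If almost every point of a set $Y$ is the center of a disk of radius at most $s_0$ in which $\mathcal E$ has density at most $d$, then $\operatorname{area}(Y\cap\mathcal E)$ is at most $Cd$ times the area of the $s_0$-neighborhood of $Y$.

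Define $m'$ like $m(r_1)$, but using only centers within $4r_2$ of a portal. Lemma 6 and (5.2) with $\theta=1$ give
$$m'\le C\Big(m(r_2)+\frac{\log L}{r_1}m'\Big),\qquad m(r_1)\le C\big(m(r_2)+m'\big),$$
$$m(r_2)\le C\Big(m(Q)+\frac W{r_2}m(r_1)\Big).$$
Both fractions tend to zero, and all the quantities are finite. Hence $m(r_1)\le Cm(Q)$.

Almost every point is $r_1$-expandable. So (5.2) also gives $m(\theta)\le Cm(\theta r_1)$ for $\theta\le1$. Starting at $\sigma$, we reach a radius in $(1,r_1]$ after $k=O(\log L/\log\log L)$ applications. Thus
$$m(\sigma)\le C^kr_1^2\,m(r_1)\le L^{o(1)}m(Q).\qquad∎$$

## 6. The drift estimate

Write $m=m(Q)$. Lemma 7 will handle the exceptional points. For the others we need an estimate with almost no loss.

**Lemma 8.** *Let $F$ be a branch on $D(w,L^{10}\sigma)$. Suppose that $L^{20}/\sigma\le|F'|\le\ell^2$ and $\operatorname{Re}F\le Y$ there, with $\sigma\le1$. Then*
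$$d_\sigma(w)\le(1+L^{-5})\,mV(Y).$$

*Proof.* The harmonic function $\log|F'|$ is $O(L)$. So $F'/F'(w)=1+O(L^{-9})$ on $D(w,2\sigma)$, and $F$ is univalent there.

The image of $D(w,\sigma)$ lies in a disk of radius $(1+O(L^{-9}))\sigma|F'(w)|\ge L^{20}$. The $Q$-neighborhood of that disk lies in $F(D(w,2\sigma))$, where $d_Q\le mV(Y)$. Integrate this bound over the neighborhood, and pull back by $F$. ∎

In the cylinder $\mathbb C/2\pi i\mathbb Z$, let
$$A_i=\Big\{\frac{x_{i+1}+x_i}2\le\operatorname{Re}w\le\frac{x_i+x_{i-1}}2\Big\}.$$
Its area is $|A_i|=(2\pi+o(1))L$.

**Lemma 9.** *If $i$ is a waiting stage with $x_i\le-10.5\Lambda\ell$, then*
$$|A_i\cap\mathcal E|\le mV(x_i)\Big(|A_i|-\frac{\vartheta}{2\Lambda}\Big).$$

*Proof.* Use the coordinate $X=\varsigma_ie^{w-x_i}$. Area becomes $\mu$, and $\ell^{-1/2}/\Omega\le|X|\le\ell^{1/2}\Omega$ on $A_i$. Split $A_i$ at $|X|=L^{50}$.

In each part, the area of $\mathcal E$ is at most the integral of $d_\sigma$ over the $\sigma$-neighborhood of that part. We use $\sigma=L^{-20}$ in the outer part and $\sigma=L^{-K-70}$ in the inner part. By Lemma 7, the added collars contribute at most $L^{-19}mV(x_i)$.

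In the outer part, Lemma 8 applied to $F_i$ gives
$$d_\sigma(w)\le(1+O(L^{-3}))\,mV(x_i).\tag{6.1}$$

For the inner part, consider the layers and portal that form the waiting map of stage $i$. Let $e$ be the index of the stage that is its layer $0$. Then
$$x_e-o_0=\log(N\delta/2)\asymp\sqrt L.$$
By (4.8) and (S2), on $D(w,L^{10}\sigma)$ the values of $F_i$ lie within $L^{-K}$ of $o_0+X(w)$. There are three cases.

**Case 1: $X$ is regular and $\operatorname{Re}X\ge-2W$.** Follow $F_i$ by all the layers and then by a branch of $\ell\log\Pi$. By Lemma 2(a) and (4.6), the derivative has modulus
$$|X|\exp(\operatorname{Re}X)\,\ell N^{O(1)}\in[\ell^{1/3},\ell^2].$$
The real part of the image is $x_i+\ell\big(\log|\Phi(y(X))|+O(L^{-3})\big)$. Lemma 8 gives
$$d_\sigma(w)\le(1+O(L^{-3}))\,mV(x_i)\,|\Phi(y(X))|^{1/\Lambda}.\tag{6.2}$$
The set $\mathcal R$ of these $X$ satisfies the hypothesis of Lemma 3.

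**Case 2: Case 1 fails, but one of the following holds.**

* $o_0+X\in Z_k$ for some $k$ with $b_k\le x_i+\ell L^{-3}$.
* $x_e+(K+100)\log L\le\operatorname{Re}(o_0+X)\le x_e+W$. In this case put $k=e$.

Here $|X|\ge1$. The branch $F_k\circ F_i$ has derivative of modulus between $L^{K+99}$ and $\ell^2$. Its real part is at most $x_i+O(\ell L^{-3})$. So (6.1) holds.

**Case 3: all remaining points.** They lie in the following four sets. We use the fact that a strip $a\le\pm\operatorname{Re}X\le b$, with $a>0$, has $\mu$-measure $\pi\log(b/a)$.

* The non-regular points satisfying (R1). They have measure $O(L^{-\gamma})$ by Lemma 3.
* The other remaining points of $T_e-o_0$. They lie in a strip of width $O(\log L)$ at distance comparable to $\sqrt L$ from $0$. Its measure is $O(L^{-1/2}\log L)$.
* The strips $T_k-o_0$ with $k\ne e$. By (4.1), those meeting $|X|\le L^{50}$ have total measure at most
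$$C\sum_{1\le j\le L^{50}}\frac W{jL}=O(L^{-2/5}\log L).$$
* The strips $Z_k-o_0$ with $b_k>x_i+\ell L^{-3}$. In the range considered there are at most two per block. By (4.7) there are none in the block containing stage $e$. Blocks are separated by waits of at least $L^3$ stages, so the total measure is $O(L^{-3}\log L)$.

By Lemma 7, Case 3 contributes at most $L^{-\gamma+o(1)}mV(x_i)$.

Now integrate (6.1) and (6.2), and apply Lemma 3. We obtain
$$\frac{|A_i\cap\mathcal E|}{mV(x_i)}\le|A_i|-\frac{\vartheta+o(1)}\Lambda+O(L^{-2})+L^{-\gamma+o(1)}.$$
Since $\Lambda=(\log L)^2$, the last two terms are $o(1/\Lambda)$. ∎

*Proof of Theorem C(c).* Let $\operatorname{Re}w\le-11\Lambda\ell$. Cover $D(w,Q)$ by rectangles of height $2\pi$ that represent the sets $A_i$. Their total area is $(1+O(L/Q))\pi Q^2$. For these rectangles, $V(x_i)=(1+O(Q/\ell))V(w)$.

Non-waiting stages account for a fraction $O(L^{-3})$ of this area. Apply Lemma 7 to them, and Lemma 9 to the others. This gives
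$$\frac{d_Q(w)}{V(w)}\le m\Big(1-\frac{\vartheta}{20L\Lambda}+L^{-3+o(1)}\Big)\le m\Big(1-\frac{\vartheta}{40L\Lambda}\Big).$$
Since $m$ is finite, it follows that $m=e^{11}$.

This bound does not depend on the escape time $t$. Let $t\to\infty$. In the coordinate $w$, the basin of infinity then has density at most $e^{11}V(w)$ in every disk $D(w,Q)$.

Finally, $V(w)=|z|^{1/\Lambda}$ for $z=e^{w/\ell}$. Changing variables and summing over strips of width $Q$ gives
$$\operatorname{area}(D(0,r)\setminus K(f))=O(r^{2+1/\Lambda}).\qquad∎$$

## References

[AL] A. Avila, M. Lyubich, *Lebesgue measure of Feigenbaum Julia sets*, Ann. of Math. 195 (2022).

[BC] X. Buff, A. Chéritat, *Quadratic Julia sets with positive area*, Ann. of Math. 176 (2012).

[BH] B. Branner, J. H. Hubbard, *The iteration of cubic polynomials. Part II*, Acta Math. 169 (1992).

[BKNS] H. Bruin, G. Keller, T. Nowicki, S. van Strien, *Wild Cantor attractors exist*, Ann. of Math. 143 (1996).

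[DL] D. Dudko, M. Lyubich, *Local connectivity of the Mandelbrot set at some satellite parameters of bounded type*, Geom. Funct. Anal. 33 (2023).

[DS] A. Dudko, S. Sutherland, *On the Lebesgue measure of the Feigenbaum Julia set*, Invent. Math. 221 (2020).

[KS] O. Kozlovski, S. van Strien, *Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials*, Proc. London Math. Soc. 99 (2009).

[LS1] G. Levin, G. Świątek, *Hausdorff dimension of Julia sets of Feigenbaum polynomials with high criticality*, Comm. Math. Phys. 258 (2005).

[LS2] G. Levin, G. Świątek, *Measure of the Julia set of the Feigenbaum map with infinite criticality*, Ergodic Theory Dynam. Systems 30 (2010).

[Ly] M. Lyubich, *On the Lebesgue measure of the Julia set of a quadratic polynomial*, arXiv:math/9201285.

[P] L. Pathirana, *Cantor Julia sets of positive area in non-autonomous dynamics*, arXiv:2611.21499.

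[QY] W. Qiu, Y. Yin, *Proof of the Branner–Hubbard conjecture on Cantor Julia sets*, Sci. China Ser. A 52 (2009).

[SN] S. van Strien, T. Nowicki, *Polynomial maps with a Julia set of positive Lebesgue measure: Fibonacci maps*, arXiv:math/9402215, with editor's note.

[Y1] F. Yang, *Cantor Julia sets with Hausdorff dimension two*, arXiv:1802.01063.

[Y2] F. Yang, *Rational maps with smooth degenerate Herman rings*, Adv. Math. (2024).

[Z] R. Zhang, *Zero area of quartic Fibonacci Julia sets*, arXiv:2611.18993.
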